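\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{Lem}{Lemma}[section]
\newtheorem{Facts}[Lem]{Facts}
\newtheorem{Thm}[Lem]{Theorem}
\newtheorem{Cor}[Lem]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Lem]{Definition}
\newtheorem{Asm}[Lem]{Assumption}

\DeclareMathOperator{\cf}{cf}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\EG}{\mathrm{EG}}
\newcommand{\Levy}{\mathrm{Levy}}
\newcommand{\pow}{\mathcal{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\res}{{\upharpoonright}}

\begin{document}

\title{Complete quotients without precipitous ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sikorski asked whether $\pow(X)/I$ can be complete for a nontrivial countably complete ideal $I$. We determine the consistency strength of a positive answer: it lies below an $\omega$-Erd\H{o}s cardinal. In forcing extensions of $L$, the algebra $\pow(S)/\NS$ can be complete for a stationary $S\subseteq\omega_1$, and also for a stationary $S\subseteq\omega_2$.
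\end{abstract}

\maketitle

\section{Introduction}

An ideal on a set $X$ is always proper, countably complete, and contains the singletons. $\NS$ is the nonstationary ideal, and $E^\kappa_\mu$ is the set of ordinals below $\kappa$ of cofinality $\mu$.

In 1949 Sikorski \cite{Si} asked whether the Boolean algebra $\pow(X)/I$ can be complete. It is complete if $I$ is a $\kappa$-complete, $\kappa^+$-saturated ideal on $\kappa$. Such ideals are precipitous, so they require a measurable in an inner model.

Kanamori and Shelah \cite{KS} studied completeness without saturation. From a Woodin cardinal they obtained a model of CH and $2^{\aleph_1}=\aleph_3$ in which $\pow(S)/\NS$ is complete, but not $\aleph_2$-cc, for some stationary $S\subseteq\omega_1$. They also proved that a $\kappa$-complete ideal on $\kappa$ with complete quotient gives an inner model with a measurable, provided that $\kappa\geq\omega_3$.

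This leaves open the cardinals $\omega_1$ and $\omega_2$, and with them the strength of Sikorski's question itself. Is a measurable necessary? Must an ideal with complete quotient be precipitous?

Both answers are negative, for both cardinals. The exact strength is given by a game. Let $\kappa<\delta$ be inaccessible. In the extension game $\EG(\kappa,\delta)$, player I names subsets $A_0,A_1,\dots$ of $V_\kappa$, and player II has to extend them, one at a time, to subsets of $V_\delta$ so that $V_\kappa$ remains an elementary substructure of $V_\delta$.

\begin{Thm}\label{thm:main}
The following are equiconsistent over ZFC:
\begin{enumerate}
\item There is an ideal $I$ on some set $X$ such that $\pow(X)/I$ is complete.
\item CH holds, $2^{\aleph_1}=\aleph_3$, and for some stationary $S\subseteq\omega_1$ the algebra $\pow(S)/\NS$ is isomorphic to the completion of $\Levy(\omega,{<}\omega_3)$.
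\item $\pow(S)/\NS$ is complete for some stationary $S\subseteq E^{\omega_2}_{\omega_1}$.
\item II has a winning strategy in $\EG(\kappa,\delta)$ for some inaccessibles $\kappa<\delta$.
\end{enumerate}
In fact, each of these statements implies that (4) holds in $L$. If (4) holds in $L$, then each of (2) and (3) holds in a set generic extension of $L$.
\end{Thm}

An $\omega$-Erd\H{o}s cardinal gives a transitive model of (4). Our models of (2) and (3) contain no precipitous ideals at all, and they show that the bound $\omega_3$ of Kanamori and Shelah is optimal. The restriction to $S$ in (2) cannot be dropped (Corollary~\ref{cor:full}).

The forcing is based on an idea of Kellner, Pauna and Shelah \cite[Section 5]{KPS}. To give the empty player a winning strategy in the Banach Mazur game, they add Cohen sets on demand and shoot clubs that avoid certain subsets of these Cohen sets. The iteration can be presented by rectangular matrices, and it is closed because a limit row may carry $0$ in the Cohen columns and $1$ in the club columns. Here the Cohen sets represent Boolean values instead of moves, and the clubs destroy the sets of value zero. The limit rows also allow us to build master conditions without a wellfounded ultrapower.

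Several other ideas are borrowed. The plan of adjoining suprema along an iteration is from \cite{KS}. Chains of partial master conditions go back to Magidor \cite{Ma}. Replacing a Levy generic by a generic wellorder of a symmetric model is Woodin's method for dense ideals; see \cite{Fo10} and \cite{Es}. Statement (4) is a virtual large cardinal property in the sense of \cite{GS}, and similar games appear in \cite{BGS}.

Partially wellfounded generic ultrapowers in the absence of precipitous ideals were studied by Gitik and Magidor \cite{GM}, and in extensions of $L$ by Ferber and Gitik \cite{FG}.

\section{Extension maps, the extension game, and $0^\#$}

$H(\lambda)$ is the collection of sets of hereditary size less than $\lambda$. In a forcing, $q\leq p$ means that $q$ is stronger. A player \emph{wins} a game if that player has a winning strategy.

\begin{Def}
\begin{itemize}
\item Let $M\subseteq N$ be transitive sets and $\mathcal F\subseteq\pow(M)$. An \emph{extension map} from $(M,\mathcal F)$ to $N$ assigns to each $A\in\mathcal F$ a set $A^*\subseteq N$ such that
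\[(M,\in,A)_{A\in\mathcal F}\prec(N,\in,A^*)_{A\in\mathcal F}.\]
Our sets $M$ are closed under pairing, so relations and functions on $M$ count as subsets of $M$.
\item At stage $n<\omega$ of $\EG(\kappa,\delta)$, I plays $A_n\subseteq V_\kappa$ and II plays $A_n^*\subseteq V_\delta$. II wins the run if for all $n$
\[(V_\kappa,\in,A_0,\dots,A_n)\prec(V_\delta,\in,A_0^*,\dots,A_n^*).\]
\item Let $W$ be an inner model. A \emph{normal $W$-ultrafilter} on $\kappa$ is an ultrafilter $U$ on $\pow(\kappa)^W$ without bounded sets, such that every $f\in W$ that is regressive on a set in $U$ is constant on a set in $U$. Such a $U$ contains all clubs of $W$.
\end{itemize}
\end{Def}

We use the following standard results; see \cite{Je}.

\begin{Facts}\label{facts}
\begin{enumerate}
\item (Kunen) $0^\#$ exists iff there is a nontrivial elementary embedding $L\to L$. Set forcing does not add $0^\#$. So no set generic extension of $L$ has a precipitous ideal.
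\item (Jensen) If $0^\#$ does not exist, then every set $X\subseteq L$ is contained in a constructible set of size at most $|X|+\aleph_1$.
\item Let $\mathbb A$ be a complete subalgebra of a complete Boolean algebra $\BB$, and let $G$ be $\mathbb A$-generic. Then $\BB/G$ is complete in $V[G]$, and $\BB$ is equivalent to $\mathbb A*\BB/\dot G$. If $\delta$ is regular and $\BB$ is $\delta$-cc, then so is $\BB/G$. Every model of ZFC between $V$ and a $\BB$-extension of $V$ is such a $V[G]$.
\end{enumerate}
\end{Facts}

\begin{Lem}\label{lem:abs}
Let $M$ be a transitive model of ZFC in which $\kappa<\delta$ are inaccessible. Suppose that there is an extension map from $(V_\kappa^M,V_{\kappa+1}^M)$ to $V_\delta^M$, not necessarily in $M$, all of whose values are in $M$. Then II wins $\EG(\kappa,\delta)$ in $M$.
\end{Lem}

\begin{proof}
The game is closed for II, so otherwise I has a winning strategy in $M$. The positions that follow this strategy and are not yet lost for II form a tree with a rank function in $M$. But answering each $A$ by $A^*$ produces an infinite branch.
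\end{proof}

The lemma applies to any nontrivial elementary $j:M\to M$, with $\kappa$ the critical point and $\delta=j(\kappa)$. So if $0^\#$ exists, then \ref{thm:main}(4) holds in $L$. If $\lambda$ is the least $\omega$-Erd\H{o}s cardinal, then shifting an $\omega$-sequence of indiscernibles for $V_\lambda$ (with Skolem functions) gives such a $j$ on the collapse of their Skolem hull. This is a countable transitive model of \ref{thm:main}(4).

\section{Overview of the proof}

Each of (2) and (3) in Theorem~\ref{thm:main} implies (1). The rest has three steps.

\subsection*{Step 1}
In Section~\ref{sec:L} we show that each of (1) and (4) implies (4) in $L$. The generic ultrapower of a complete quotient may be illfounded, but its wellfounded part is long enough to provide the answers of II.

\subsection*{Step 2}
In Section~\ref{sec:force} we assume that $\kappa=\mu^+$ is $\omega_1$ or $\omega_2$, and that some forcing $R$ turns $\delta$ into $\mu^+$ and creates enough extension maps from $H(\kappa)$ to $H(\delta)$. We construct a forcing $Q$, a complete algebra $\BB$ that absorbs $R$ and $Q$, and a $\BB$-name $\dot U$ for a normal $V[G]$-ultrafilter, where $G$ is $Q$-generic. In $V[G]$ we then have a homomorphism
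\[e:\pow(\kappa)\to\BB/G,\qquad e(X)=\|X\in\dot U\|.\]
The Cohen columns of $Q$ make $e$ surjective. The club columns turn its kernel into the restriction of $\NS$ to a set $S$.

\subsection*{Step 3}
In Section~\ref{sec:levy} we start with (4) in $L$ and force the assumption of Step~2, once for $\kappa=\omega_1$ and once for $\kappa=\omega_2$.

\section{A complete quotient lets II win in $L$}\label{sec:L}

\begin{Thm}\label{thm:lower}
Each of \ref{thm:main}(1) and \ref{thm:main}(4) implies that \ref{thm:main}(4) holds in $L$.
\end{Thm}

Both implications use the following lemma.

\begin{Lem}\label{lem:toL}
Let $\kappa<\delta$ be uncountable regular cardinals of $L$. Suppose that in some generic extension of $V$, $\cf(\delta)>\omega$ and there is an extension map from $(L_\kappa,\pow(L_\kappa)^L)$ to $L_\delta$. Then in $L$, $\kappa$ and $\delta$ are inaccessible and II wins $\EG(\kappa,\delta)$.
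\end{Lem}

\begin{proof}
A largest cardinal of $L_\kappa$ would also be the largest cardinal of $L_\delta$, which is impossible as $\kappa$ is a cardinal of $L$. So neither model has a largest cardinal, and $\kappa$ and $\delta$ are inaccessible in $L$. By Lemma~\ref{lem:abs} it remains to show that each $A^*$ is constructible.

Pick a limit $\gamma$ with $\kappa<\gamma<(\kappa^+)^L$ and $A\in L_\gamma$, and a constructible bijection $\pi:\kappa\to L_\gamma$. Let $E$ be the pullback of $\in$ under $\pi$, let $c=\pi^{-1}\res L_\kappa$ and $\alpha_0=\pi^{-1}(A)$. By elementarity, the restriction of $E^*$ to any $\alpha<\delta$ has a rank function. As $\cf(\delta)>\omega$, $E^*$ is wellfounded. Since $(\delta,E^*)$ is elementarily equivalent to $L_\gamma$, it collapses to a level of $L$, say by $\pi'$.

The $E$-predecessors of $c(x)$ are the $c(y)$ for $y\in x$, and those of $\alpha_0$ are the $c(y)$ for $y\in A$. The same holds for $E^*$, $c^*$ and $A^*$. By $\in$-induction $\pi'(c^*(x))=x$ for all $x\in L_\delta$, and so $A^*=\pi'(\alpha_0)\in L$.
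\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Assume (4). Collapse $2^\kappa$ to $\omega$, and let I list $\pow(L_\kappa)^L$ against the winning strategy of II. All finite parts of this run are in $V$, so the answers form an extension map as in Lemma~\ref{lem:toL}.

Now assume that $\pow(X)/I$ is complete. We may assume that $0^\#$ does not exist. Let $\kappa$ be least such that some $I$-positive set $Y$ is a union of $\kappa$ members of $I$. Then $\kappa$ is regular and uncountable, and $I$ is $\kappa$-complete. Fix $f:Y\to\kappa$ with all fibers in $I$. Let $G\ni Y$ be generic for $\pow(X)/I$, and let $j:V\to M$ be the generic ultrapower, with transitive wellfounded part. Then $j$ is the identity on $\kappa$, and in $M$ we have $\alpha<[f]<j(\kappa)$ for all $\alpha<\kappa$.

For $\gamma<\kappa$, every $z\subseteq\gamma$ in $V[G]$ belongs to $M$. Indeed, by completeness there are sets $X_\alpha$ representing $\|\alpha\in\dot z\|$, and the function $x\mapsto\{\alpha<\gamma: x\in X_\alpha\}$ represents $z$. In particular, cardinals below $\kappa$ are preserved.

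We claim that $\kappa\leq\omega_2$ (this is a weak form of the theorem of \cite{KS}). Otherwise $\omega_1$ and $\omega_2$ are preserved. Let $U=\{A\in\pow(\kappa)^L: f^{-1}(A)\in G\}$. In $V[G]$, any countably many $A_n\in U$ belong to a constructible $\mathcal Y\subseteq\pow(\kappa)$ with $|\mathcal Y|^L<\omega_2$, by \ref{facts}(2). By GCH in $L$, the partition of $\kappa$ generated by $\mathcal Y$ has at most $\omega_2<\kappa$ pieces. One piece is in $U$, and it is contained in every $A_n$. So the ultrapower of $L$ by the nonprincipal $U$ is wellfounded, contradicting \ref{facts}(1).

Thus $\kappa=\mu^+$ with $\mu\in\{\omega,\omega_1\}$. Since $M$ and $V[G]$ have the same subsets of $\mu$, they have the same wellorders of $\mu$. So $j(\kappa)$ is in the wellfounded part of $M$ and equals $\delta=(\mu^+)^{V[G]}$. Hence $j(L_\kappa)=L_\delta$, and Lemma~\ref{lem:toL} applies to $A\mapsto j(A)$.
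\end{proof}

\begin{Cor}\label{cor:full}
If CH holds and $\pow(\omega_1)/\NS$ is complete, then $0^\#$ exists.
\end{Cor}

\begin{proof}
Suppose not, and use the notation above, with $\kappa=\omega_1$. Restrict the algebra to a stationary $Y$ deciding $\delta$, and let $\lambda=2^\kappa$. Every $A\subseteq\kappa$ in $V$ equals $j(A)\cap\kappa\in M$, and $M$ satisfies CH. So $|\lambda|\leq\delta$ in $V[G]$. A complete algebra of size at most $\lambda$ has no antichain of size $\lambda$. Thus its saturation is at most $\lambda$. The saturation is regular and remains a cardinal, so the restricted algebra is $\delta$-cc. As $\aleph_2$-saturated ideals on $\omega_1$ are precipitous, $\delta\geq\omega_3$.

Let $Z$ be the set of countable $L$-regular ordinals. Since $\kappa\in j(Z)$ for every generic, $Z$ contains a club $C$. Then $j(C)$ is a club of $L$-regular ordinals in $\delta$, and by the $\delta$-cc it contains a club from $V$. So in $V$ some $L$-regular ordinal above $\omega_2$ has cofinality $\omega$, contradicting \ref{facts}(2).
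\end{proof}

\section{Forcing the quotient to be complete}\label{sec:force}

Let $\mu\in\{\omega,\omega_1\}$, $\kappa=\mu^+$ and $\HH=H(\kappa)$, all computed in $V$, and let $\delta>\kappa^+$ be regular. A \emph{small extension} of a model is an extension by a ${<}\mu$-closed poset of size at most $\mu$. For $\mu=\omega$ this just means a countable poset.

We will work in outer models in which $\delta=\mu^+$. There, ``extension map'' means an extension map from $(\HH,\pow(\HH)^V)$ to $H(\delta)$. A \emph{promise} is a subset $\Gamma$ of $\pow(\HH)^V\times H(\delta)$ of size at most $\mu$. An extension map \emph{keeps} $\Gamma$ if $x\in A^*$ for all $(A,x)\in\Gamma$.

\begin{Asm}\label{asm}
$2^\mu=\kappa$, $\delta^{<\delta}=\delta$, and $\gamma^\kappa<\delta$ for all $\gamma<\delta$. $R$ is a $\delta$-cc poset of size at most $\delta$, and the following holds for every $R$-generic $K$.
\begin{itemize}
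\item[(A)] In $V[K]$, $\mu^{<\mu}=\mu$ and $2^\mu=\mu^+=\delta$, and every sequence of fewer than $\mu$ ordinals below $\kappa$ belongs to $V$.
\item[(B)] A fixed formula with parameters from $V[K]$ defines, in each small extension $V'$ of $V[K]$, a nonempty set of \emph{good} promises such that:
\begin{itemize}
\item[(B1)] The union of an increasing sequence of good promises of nonzero length less than $\delta$ is good.
\item[(B2)] A good promise remains good in small extensions of $V'$.
\item[(B3)] Each good promise is kept by an extension map $*\in V'$ such that every promise kept by $*$ is contained in a good promise kept by $*$.
\end{itemize}
\end{itemize}
\end{Asm}

\begin{Thm}\label{thm:force}
Under Assumption~\ref{asm} there is a ${<}\kappa$-closed, $\kappa^+$-cc poset forcing that $2^\kappa=\delta$ and that $\pow(S)/\NS$ is complete for some stationary $S\subseteq E^\kappa_\mu$. If $\mu=\omega$, then this algebra is the completion of $R$ in the extension.
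\end{Thm}

The proof takes up the rest of this section. Note that by (A), $\cf(\kappa)=\mu$ in $V[K]$ and in its small extensions.

\subsection{The matrix forcing}

A \emph{matrix} is a function $p:\varepsilon\times u\to2$, where the \emph{height} $\varepsilon<\kappa$ is a successor ordinal, and $u=u(p)\subseteq\delta$ contains $0$ and has size at most $\mu$. Matrices are ordered by reverse inclusion. Odd ordinals are called \emph{Cohen columns}, and nonzero even ordinals \emph{club columns}. We use three operations.
\begin{itemize}
\item If $0\in a$, then $p\res a$ is the restriction of $p$ to the columns in $a$.
\item If $u(r)\subseteq a$ and $r\leq p\res a$, then $p\oplus r$ is obtained from $p\cup r$ by filling all columns with zeros up to the height of $r$.
\item Let $(p_i)_{i<\rho}$ be decreasing, $0<\rho<\kappa$. If $\bigcup p_i$ has successor height, then $\lim p_i=\bigcup p_i$. Otherwise $\lim p_i$ has one more row, with $1$ in the club columns and $0$ in the others.
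\end{itemize}

For each club column $\xi$ we will choose a set $a_\xi\subseteq\xi$ and a name $\dot Y_\xi$. Given these choices below $\alpha$, where $1\leq\alpha\leq\delta$, we define:

\begin{Def}\label{def:Q}
A set $a\subseteq\alpha$ is a \emph{support} if $0\in a$ and $a_\xi\subseteq a$ for all club columns $\xi\in a$. $\cA_\alpha$ is the set of supports $a\subseteq\alpha$ of size at most $\kappa$. For a support $a$, $Q_a$ consists of the matrices $p$ with $u(p)\subseteq a$ such that
\begin{itemize}
\item[(i)] $p(\nu,0)=1$ implies $\cf(\nu)=\mu$,
\item[(ii)] for each club column $\xi\in u(p)$, the set $\{\nu:p(\nu,\xi)=1\}$ is closed,
\item[(iii)] if $\xi$ is a club column and $p(\nu,0)=p(\nu,\xi)=1$, then $p\res a_\xi$ forces in $Q_{a_\xi}$ that $\nu\notin\dot Y_\xi$.
\end{itemize}
Here $a_\xi$ will always be in $\cA_\xi$, and $\dot Y_\xi$ will be a $Q_{a_\xi}$-name for a subset of $\kappa$.
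\end{Def}

Nonzero ordinals are supports, and so are unions and intersections of supports. Every subset of $\alpha$ of size at most $\kappa$ is contained in a member of $\cA_\alpha$. We have $|Q_a|=\kappa$ for $a\in\cA_\alpha$, and $|\cA_\alpha|,|Q_\alpha|<\delta$ for $\alpha<\delta$. The next two lemmas hold no matter how $a_\xi$ and $\dot Y_\xi$ are chosen.

\begin{Lem}\label{lem:Q}
\begin{enumerate}
\item $Q_\alpha$ is closed under restriction to supports, under $\oplus$ (for $r\in Q_a$), and under $\lim$. The last two operations commute with restriction to supports.
\item $Q_\alpha$ is ${<}\kappa$-closed and $\kappa^+$-cc. For each support $a\subseteq\alpha$, $Q_a$ is a complete suborder of $Q_\alpha$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Requirement (iii) for $\xi$ refers only to the columns in $a_\xi\cup\{\xi\}$, so restriction preserves it. Its conclusion persists under extension. Neither $\oplus$ nor $\lim$ creates a new instance of its hypothesis, since a limit row has $0$ in column $0$. Requirement (ii) is preserved because zeros are appended only at successor heights, and a limit row has $1$ in the club columns. Commutation holds because restriction does not change the height.

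(2) Closure is witnessed by $\lim$. By $\kappa^{<\kappa}=\kappa$ and the $\Delta$-system lemma, among $\kappa^+$ conditions there are two of equal height that agree on their common columns. Their union is a condition. Finally, $\oplus$ shows that $p\res a$ is a reduction of $p$ to $Q_a$.
\end{proof}

So every function from $\kappa$ to $\kappa$ in the extension has a $Q_a$-name for some $a\in\cA_\alpha$. The union of the generic filter is a function on $\kappa\times\alpha$. Let $X_\xi\subseteq\kappa$ be the set given by its column $\xi$, and put $S=X_0$. If $\xi$ is a club column, then $X_\xi$ is closed, it is unbounded by density, and it is disjoint from $S\cap Y_\xi$.

If $\mu=\omega_1$, then $R$ may add countable sets of columns that no condition covers, and $Q_\alpha$ need not be $\sigma$-closed in $V[K]$. We therefore enlarge it.

\begin{Def}
In $V[K]$, let $Q^+_\alpha$ be the set of matrices $p$ such that $u(p)$ is covered by fewer than $\mu$ members of $\cA_\alpha$, and $p\res a\in Q_a$ for all $a\in\cA_\alpha$.
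\end{Def}

Here $\cA_\alpha$ and $Q_a$ are the sets defined in $V$. If $\mu=\omega$, then $Q_\alpha^+=Q_\alpha$.

\begin{Lem}\label{lem:plus}
\begin{enumerate}
\item In $V[K]$, $Q_\alpha^+$ is ${<}\mu$-closed and $\delta$-cc. If $\alpha<\delta$, it has size at most $\mu$.
\item For $1\leq\beta<\alpha$, $Q^+_\beta$ is a complete suborder of $Q^+_\alpha$ with ${<}\mu$-closed quotient.
\item In $V$, $p\mapsto(1,\check p)$ is a complete embedding of $Q_\alpha$ into $R*\dot Q^+_\alpha$.
\end{enumerate}
\end{Lem}

\begin{proof}
By (A), a sequence of fewer than $\mu$ elements of $Q_a$, for $a\in\cA_\alpha$, lies in $V$. So by \ref{lem:Q}(1), $Q^+_\alpha$ is closed under limits of length less than $\mu$, under restriction to $\beta$, and under $p\oplus r$ for $r$ in $Q_a$ or in $Q_\beta^+$.

(1) Closure follows. Each condition is a union of fewer than $\mu$ elements of $Q_\alpha$, which gives the bound on the size. For the chain condition of $Q^+_\delta$ we press down, as in \cite[Section 6]{KPS}. Let $(p_\xi)_{\xi<\delta}$ be conditions. The set $(E^\delta_\kappa)^V$ is stationary in $V[K]$. For $\xi$ in this set, $u(p_\xi)\cap\xi$ is a union of fewer than $\mu$ bounded subsets of $\xi$, so it is bounded. Hence $p_\xi\res\xi$ is constant on a stationary set. Take $\xi<\xi'$ in that set with $u(p_\xi)\subseteq\xi'$. Then $p_{\xi'}\oplus p_\xi$ extends both conditions.

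(2) Again $p\res\beta$ is a reduction of $p$. For a $Q^+_\beta$-generic $G^+$, the quotient consists of those $p$ with $p\res\beta\in G^+$. Let $\mu=\omega_1$, and let $(p_n)_{n<\omega}$ decrease in the quotient. By $\sigma$-closure of $Q^+_\beta$ the sequence is in $V[K]$, and some $r\in G^+$ extends all $p_n\res\beta$. Let $p$ agree with $r$ in the columns below $\beta$ and with $\lim p_n$ in the other columns, filled with zeros up to the height of $r$. If $\lim p_n$ has a new row $\varepsilon$, then $\cf^V(\varepsilon)=\omega$ by (A), so $r(\varepsilon,0)=0$ by (i). Thus no new instance of (iii) arises, and $p$ is a lower bound in the quotient.

(3) If two members of $Q_a$ have a common extension in $Q_\alpha^+$, its restriction to $a$ is one in $Q_a$. A maximal antichain of $Q_\alpha$ in $V$ is contained in some $Q_a$ with $a\in\cA_\alpha$. Given $p\in Q^+_\alpha$, choose $r\leq p\res a$ in $Q_a$ below a member of the antichain. Then $p\oplus r$ is below both $p$ and that member.
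\end{proof}

Let $\BB_\alpha$ be the completion of $R*\dot Q^+_\alpha$. These algebras are $\delta$-cc, have size at most $\delta$, and form a chain of complete subalgebras. By the $\delta$-cc, $\BB_\delta=\bigcup_{\alpha<\delta}\BB_\alpha$. We write $V^\alpha$ for the $\BB_\alpha$-extension, $G_\alpha$ for the induced $Q_\alpha$-generic filter, and $W_\alpha=V[G_\alpha]$. For $1\leq\beta<\alpha<\delta$, $V^\beta$ is a small extension of $V[K]$, and $V^\alpha$ is a small extension of $V^\beta$.

\subsection{Master conditions}

When a support $a$ of size at most $\kappa$ first appears, we identify $Q_a$ with a subset of $\HH$. Then the following become subsets of $\HH$ in $V$: the orders, the inclusion and restriction maps between the $Q_a$, the operations $\oplus$ and $\lim$, and the maps giving the height and any fixed column of a condition. So does the relation $p\Vdash\dot f(\nu)=\gamma$ in the variables $p,\nu,\gamma$, for each $Q_a$-name $\dot f$ for a function from $\kappa$ to $\kappa$.

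An extension map thus gives posets $Q_a^*\supseteq Q_a$ with corresponding relations and operations, which obey the same first order laws. We omit the stars on the relations and operations. All sequences in $Q_a^*$ of length less than $\delta$ belong to $H(\delta)$, so $\lim$ applies to every decreasing one.

\begin{Def}
Work in $V^\alpha$, $1\leq\alpha<\delta$, and fix an extension map.
\begin{itemize}
\item An \emph{$\alpha$-thread} is a family $q=(q_a)_{a\in\cA_\alpha}$ with $q_a\in Q_a^*$ and $q_b\res a=q_a$ for $a\subseteq b$.
\item If $q'$ is a $\beta$-thread, $\beta\leq\alpha$, then $q\leq q'$ means $q_a\leq q'_a$ for all $a\in\cA_\beta$.
\item $q$ is a \emph{master} thread if $q_a\leq p$ for all $a\in\cA_\alpha$ and $p\in G_\alpha\cap Q_a$.
\item $q$ is \emph{decisive} if for each $a\in\cA_\alpha$ and each $Q_a$-name $\dot f\in V$ for a function from $\kappa$ to $\kappa$, there is a $\gamma<\delta$ such that $q_a\Vdash\dot f(\kappa)=\gamma$ (in the starred sense).
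\end{itemize}
\end{Def}

The sets $\cA_\alpha$ and $\pow(\HH)^V$ have size at most $\mu$ in $V[K]$. So once the values $\gamma$ are fixed, each of these properties is a conjunction of at most $\mu$ statements of the form $x\in A^*$. A promise \emph{certifies} the property if it contains the corresponding pairs. The property then holds for every extension map that keeps the promise.

By recursion on $1\leq\alpha<\delta$ we will choose $\BB_\alpha$-names for $\Gamma_\alpha$ and $q^\alpha$ such that the following is forced:
\begin{itemize}
\item[$(\dagger)_\alpha$] $\Gamma_\alpha$ is a good promise containing all earlier $\Gamma_\beta$. It certifies that $q^\alpha$ is a decisive master $\alpha$-thread below all earlier $q^\beta$.
\end{itemize}
We first explain what this achieves. Assume $(\dagger)_\alpha$, and let $f:\kappa\to\kappa$ be in $W_\alpha$. Choose $a\in\cA_\alpha$ and a $Q_a$-name $\dot f$ for $f$. Let $[f]$ be the $\gamma$ for which $\Gamma_\alpha$ certifies $q^\alpha_a\Vdash\dot f(\kappa)=\gamma$. Writing $\chi_X$ for the characteristic function of $X$, put
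\[U_\alpha=\{X\in\pow(\kappa)^{W_\alpha}:[\chi_X]=1\}.\]

\begin{Lem}\label{lem:U}
$[f]$ does not depend on the choices made. $U_\alpha$ is a normal $W_\alpha$-ultrafilter, and $U_\alpha\cap W_\beta=U_\beta$ for $1\leq\beta<\alpha$.
\end{Lem}

\begin{proof}
Let $*$ keep $\Gamma_\alpha$. For $1\leq i\leq n$, let $\gamma_i$ be the value obtained from a $Q_{c_i}$-name $\dot f_i$ for $f_i$. We claim that for every $\Phi\subseteq\kappa^{n+1}$ in $V$,
\begin{equation}\label{eq:los}
(\forall\nu<\kappa)\ \Phi(\nu,f_1(\nu),\dots,f_n(\nu))\quad\text{implies}\quad\Phi^*(\kappa,\gamma_1,\dots,\gamma_n).
\end{equation}
Let $b=\bigcup c_i$, and let $p\in G_\alpha\cap Q_b$ force the left side. The following is true in $\HH$: if $r\leq p$ is in $Q_b$ and $r\res c_i\Vdash\dot f_i(\nu)=\eta_i$ for all $i$, then $\Phi(\nu,\eta_1,\dots,\eta_n)$. By elementarity we may apply this with $r=q^\alpha_b$ and $\nu=\kappa$, which proves \eqref{eq:los}.

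Taking equality for $\Phi$ shows that $[f]$ is well defined. Applied to characteristic functions, \eqref{eq:los} shows that $U_\alpha$ is an ultrafilter without bounded sets. If $f$ is regressive on $X\in U_\alpha$, then \eqref{eq:los} for ``$\chi_X(\nu)=1\to f(\nu)<\nu$'' gives $[f]=\gamma<\kappa$. Put $Y=f^{-1}\{\gamma\}$. Then \eqref{eq:los} for ``$f(\nu)=\gamma\to\chi_Y(\nu)=1$'' gives $Y\in U_\alpha$. The last assertion follows from $\Gamma_\beta\subseteq\Gamma_\alpha$ and $q^\alpha\leq q^\beta$.
\end{proof}

Once $(\dagger)_\alpha$ is achieved, bookkeeping assigns a task to column $\alpha$.
\begin{itemize}
\item A Cohen column $\alpha$ receives an element $b_\alpha\in\BB_\alpha$.
\item A club column $\alpha$ receives some $a_\alpha\in\cA_\alpha$ and a nice $Q_{a_\alpha}$-name $\dot Z$ for a subset of $\kappa$. If $\BB_\alpha$ forces $\dot Z\notin\dot U_\alpha$, we put $\dot Y_\alpha=\dot Z$. Otherwise $\dot Y_\alpha$ names the empty set.
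\end{itemize}
This determines $Q_{\alpha+1}$. At most $\delta$ tasks appear at any stage. So we can arrange that every element of $\BB_\delta$ and every pair $(a,\dot Z)$ is treated at some point.

\begin{Lem}\label{lem:rec}
The recursion can be carried out. Moreover, we can ensure that $S\in U_1$, and that $\|\dot X_\beta\in\dot U_{\beta+1}\|=b_\beta$ for each Cohen column $\beta$.
\end{Lem}

\begin{proof}
By the maximum principle it is enough to find $\Gamma_\alpha$ and $q^\alpha$ in $V^\alpha$. Let $\Gamma$ be the union of the earlier $\Gamma_\beta$, or any good promise if $\alpha=1$. It is good by (B2) and (B1). Fix $*$ as in (B3). The earlier threads have all their certified properties with respect to $*$. We first find a master $\alpha$-thread $q$ below them.

\emph{Case 1: $\alpha=1$.} The only support is $\{0\}$. By elementarity, $Q^*_{\{0\}}$ corresponds to the binary sequences of successor length less than $\delta$ that have the value $1$ only at points of cofinality $\mu$. Since $\cf(\kappa)=\mu$, we can take the sequence $\chi_S{}^\frown1$. Any decisive thread below it puts $S$ into $U_1$.

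\emph{Case 2: $\alpha$ is a limit.} For $a\in\cA_\alpha$, the conditions $q^\beta_{a\cap\beta}$, $1\leq\beta<\alpha$, decrease in $Q_a^*$. Let $q_a$ be their limit. Limits commute with restrictions, so $q$ is a thread, and it is below each $q^\beta$.

Let $p\in G_\alpha\cap Q_a$. In $V$, $p$ is the union of at most $\mu$ conditions $p\res\beta$ with $\beta<\alpha$. The set of these conditions is an element of $\HH$, and $\HH$ satisfies that each of its lower bounds extends $p$. Since $q_a$ is a lower bound, $q_a\leq p$.

\emph{Case 3: $\alpha=\beta+1>1$.} The conditions $q^\beta_a$ have a common height $\varepsilon$, and $\varepsilon>\kappa$ by Case~1. If $\beta$ is a club column, let $i=1$. If it is a Cohen column, let $i=1$ if $b_\beta$ is in the generic filter, and $i=0$ otherwise. Let $d$ be the sequence $\chi_{X_\beta}{}^\frown i$, followed by zeros up to length $\varepsilon$. Note that $d\in H(\delta)$.

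For $a\in\cA_\alpha$ with $\beta\notin a$, put $q_a=q^\beta_a$. If $\beta\in a$, let $q_a$ be $q^\beta_{a\cap\beta}$ with $d$ attached as column $\beta$. By elementarity this gives an element of $Q_a^*$, provided that (ii) and (iii) hold for the new column when $\beta$ is a club column.

Requirement (ii) holds because $X_\beta\cup\{\kappa\}$ is closed. For (iii), consider first $\nu\in S\cap X_\beta$. Some $p\in G_\alpha$ has $p(\nu,0)=p(\nu,\beta)=1$. Then $p\res a_\beta\in G_\beta$ forces $\nu\notin\dot Y_\beta$, and so does the stronger condition $q^\beta_{a_\beta}$. The only other instance is $\nu=\kappa$. We chose $\dot Y_\beta$ so that $Y_\beta\notin U_\beta$, and this says precisely that $q^\beta_{a_\beta}\Vdash\kappa\notin\dot Y_\beta$.

The same $d$ is used for all $a$, so $q$ is a thread. It is a master thread since $q^\beta$ is one and $d$ extends column $\beta$ of every $p\in G_\alpha$. Any decisive thread below $q$ gives $[\chi_{X_\beta}]=i$, as required.

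\emph{Making $q$ decisive.} There are at most $\mu$ requirements, each given by some $a$ and the forcing relation of some $\dot f$. By elementarity there are $r\leq q_a$ in $Q^*_a$ and $\gamma<\delta$ with $r\Vdash\dot f(\kappa)=\gamma$. Put
\[q'_b=(q_{a\cup b}\oplus r)\res b\qquad(b\in\cA_\alpha).\]
By \ref{lem:Q}(1) and elementarity, $q'$ is a thread, $q'\leq q$ and $q'_a=r$. We treat the requirements one after the other, applying $\lim$ coordinatewise at limit steps and at the end. This yields $q^\alpha$.

Finally, $\Gamma$ together with the pairs needed for $(\dagger)_\alpha$ is a promise kept by $*$. By (B3) it is contained in a good promise $\Gamma_\alpha$.
\end{proof}

\subsection{The quotient}

\begin{proof}[Proof of Theorem~\ref{thm:force}]
Let $G$ be $Q_\delta$-generic and $W=V[G]$. The Cohen columns give $2^\kappa\geq\delta$, and counting nice names gives equality.

$\BB_\delta$ forces that $U=\bigcup_{\alpha<\delta}U_\alpha$ is a normal $W_\delta$-ultrafilter, because each function from $\kappa$ to $\kappa$ in $W_\delta$ lies in an earlier $W_\alpha$. By \ref{lem:plus}(3) and \ref{facts}(3), $\BB_\delta/G$ is a complete Boolean algebra in $W$. Define in $W$
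\[e:\pow(\kappa)\to\BB_\delta/G,\qquad e(X)=\|\dot X\in\dot U\|/G,\]
where $\dot X$ is any $Q_\delta$-name for $X$. This is a well defined Boolean homomorphism. It is onto, since $e(X_\beta)=b_\beta/G$ for all Cohen columns $\beta$.

If $X\cap S$ is nonstationary, then $e(X)=0$, because $U$ contains $S$ and all clubs of $W$. In particular $S$ is stationary.

Conversely, suppose $e(X)=0$. Then some $p\in G$ forces in $\BB_\delta$ that $\dot X\notin\dot U$. Let $\dot Z$ name the set that equals $\dot X$ if $p$ is in the generic filter, and is empty otherwise. We can take $\dot Z$ to be a nice $Q_a$-name with $a\in\cA_\delta$. The pair $(a,\dot Z)$ is assigned to some club column $\alpha$. Now $\BB_\delta$ forces $\dot Z\notin\dot U$, so its complete subalgebra $\BB_\alpha$ forces $\dot Z\notin\dot U_\alpha$. Hence $Y_\alpha=X$, and the club $X_\alpha$ is disjoint from $X\cap S$.

So $e$ induces an isomorphism from $\pow(S)/\NS$ onto $\BB_\delta/G$. If $\mu=\omega$, then $\BB_\delta$ is the completion of $R\times Q_\delta$, and $\BB_\delta/G$ is the completion of $R$ in $W$.
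\end{proof}

\section{Collapsing $\kappa$ to $\omega_1$ or $\omega_2$}\label{sec:levy}

It remains to obtain Assumption~\ref{asm}.

\begin{Thm}\label{thm:prep}
Suppose that in $L$, $\kappa<\delta$ are inaccessible and II wins $\EG(\kappa,\delta)$. Let $\mu\in\{\omega,\omega_1^L\}$. Then Assumption~\ref{asm} holds for $\mu,\kappa,\delta$ in a set generic extension of $L$. For $\mu=\omega$ we can have $\delta=\omega_3$ and $R=\Levy(\omega,{<}\delta)$.
\end{Thm}

$\Levy(\mu,{<}\lambda)$ is weakly homogeneous, and it is $\lambda$-cc if $\lambda$ is regular and $\gamma^{<\mu}<\lambda$ for all $\gamma<\lambda$. We also need the following known results.

\begin{Facts}\label{levy}
\begin{enumerate}
\item (Solovay, see \cite{Je}) Let $\lambda$ be inaccessible in $M$, let $M'$ be a $\Levy(\omega,{<}\lambda)$-extension of $M$, and let $h\in M'$ be $M$-generic for a poset of size less than $\lambda$. Then $M'$ is a $\Levy(\omega,{<}\lambda)$-extension of $M[h]$.
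\item (Woodin, see \cite{BB}) Let $\lambda$ be inaccessible in $M$. Let $M'$ be a generic extension in which $\lambda=\omega_1$ and each real lies in an intermediate extension of $M$ by a poset of size less than $\lambda$. Then in a generic extension of $M'$ there is a $\Levy(\omega,{<}\lambda)$-extension of $M$ with the same reals as $M'$.
\item (Absorption, see \cite[Section 14]{Cu}) Assume CH. Every tail of $\Levy(\omega_1,{<}\omega_2)$ is equivalent to $\Levy(\omega_1,{<}\omega_2)$. So is this collapse preceded or followed by a $\sigma$-closed poset of size at most $\aleph_1$.
\item (Foreman \cite{Fo83}) A strategically $\sigma$-closed complete Boolean algebra with a dense set of size at most $\aleph_1$ has a $\sigma$-closed dense set. This applies to each complete subalgebra of the completion of a $\sigma$-closed poset of size at most $\aleph_1$. Under CH the $\sigma$-closed dense set can be taken of size at most $\aleph_1$.
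\item (Jensen \cite{Jen}, see also \cite{FS}) Subcomplete forcing adds no reals. The class of subcomplete forcings contains the $\sigma$-closed ones and, under CH, Namba forcing. It is closed under two-step iterations, and under revised countable support iterations with nontrivial steps in which $P_{\alpha+1}$ collapses the density of $P_\alpha$ to at most $\aleph_1$.
\end{enumerate}
\end{Facts}

\subsection{The models}

If $\mu=\omega$, let $P_\kappa$ and $P_\delta$ be trivial. If $\mu=\omega_1$, define in $L$ a revised countable support iteration. At stage $\alpha$, first collapse the larger of $\aleph_2$ and the density of $P_\alpha$ to $\omega_1$ with countable conditions, and then use Namba forcing. By \ref{levy}(5) no reals are added. Let $\lambda\in\{\kappa,\delta\}$. Direct limits are taken at $\lambda$ and at all points of cofinality $\omega_1$. So $P_\lambda$ is $\lambda$-cc and forces $\lambda=\omega_2$. We regard this direct limit as a subset of $L_\lambda$, definable there by a formula that does not depend on $\lambda$.

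In both cases let $J_\delta$ be $P_\delta$-generic over $L$, let $J_\kappa=J_\delta\cap P_\kappa$, and put $N_\lambda=L[J_\lambda]$. For $\mu=\omega_1$, stage $\kappa$ of the iteration ensures that in $N_\delta$
\[\cf(\kappa)=\omega_1\quad\text{and}\quad\cf((\kappa^+)^L)=\omega.\]
So an $\omega$-sequence in $\kappa$ from $N_\delta$ is bounded by an ordinal of size at most $\aleph_1$ in $N_\kappa$. As no reals are added, the sequence is in $N_\kappa$. In particular, $N_\kappa$ and $N_\delta$ have the same $\Levy(\mu,{<}\kappa)$.

Let $G$ be $\Levy(\mu,{<}\kappa)$-generic over $N_\delta$, and put $\HH=H(\kappa)^{N_\kappa[G]}$. Let $T$ be the set of functions in $\HH$ whose domain is an ordinal, ordered by extension. $T$ is ${<}\kappa$-closed and of size $\kappa$ in $N_\kappa[G]$, and therefore ${<}\mu$-closed in $N_\delta[G]$. Let $g:\kappa\to\HH$ be the surjection added by $T$ over $N_\delta[G]$. Put
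\[N=L(\HH,J_\kappa)\quad\text{and}\quad\bar V=N[g].\]
$N$ is a model of ZF, and $\bar V$ is a model of ZFC of the form $L[x]$ with $x\subseteq\kappa$. Since $\bar V\subseteq N_\kappa[G][g]$, it is an extension of $L$ by a forcing of size less than $\delta$, and it satisfies $H(\kappa)=\HH$ and $\kappa=\mu^+=2^\mu$. We now define the ground model $V$ and the poset $R$ of Assumption~\ref{asm}.

\begin{itemize}
\item For $\mu=\omega$, let $V=\bar V[C]$, where $C$ is $\Levy(\kappa^+,{<}\delta)$-generic over $\bar V$. Let $R=\Levy(\omega,{<}\delta)$. Then $V$ satisfies GCH and $\delta=\omega_3$, and has the same subsets of $\HH$ as $\bar V$.
\item For $\mu=\omega_1$, let $V=\bar V$. Let $K_0$ be $\Levy(\omega_1,{<}\delta)$-generic over $N_\delta[G][g]$. The model $N_\delta[G][g][K_0]$ is an extension of $L$ by a $\delta$-cc algebra of size $\delta$. By \ref{facts}(3) it is an extension $V[K]$ of $V$ by a $\delta$-cc poset $R$ of size at most $\delta$. It suffices to verify (A) and (B) for this $K$, since we can then restrict $R$ to a condition forcing them.
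\end{itemize}

In both cases the cardinal arithmetic of Assumption~\ref{asm} and clause (A) hold, and $(\kappa^+)^L$ has cofinality $\omega$ in $V[K]$. We have to prove (B).

\subsection{Extending the sets in $N$}

\begin{Lem}\label{lem:def}
Every $F\subseteq\HH$ in $N$ is definable with parameters over $(\HH,\in,B)$ for some $B\subseteq H(\kappa)^{N_\kappa}$ in $N_\kappa$.
\end{Lem}

\begin{proof}
Call $h\in\HH$ a \emph{factor} if it is $N_\kappa$-generic for some $\Levy(\mu,{<}\beta)$ with $\beta<\kappa$, and every $y\in\HH$ lies in a model $N_\kappa[h][k]$, where $k\in\HH$ is $N_\kappa[h]$-generic for a ${<}\mu$-closed poset in $H(\kappa)^{N_\kappa[h]}$. This is first order over $\HH$ with a predicate for $H(\kappa)^{N_\kappa}$. Each $G\res\beta$ is a factor.

If $h$ is a factor, then $N_\kappa[G]$ is a $\Levy(\mu,{<}\kappa)$-extension of $N_\kappa[h]$. For $\mu=\omega$ this is \ref{levy}(1). For $\mu=\omega_1$, choose $\beta$ and then $k$ such that
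\[N_\kappa[h]\subseteq N_\kappa[G\res\beta]\subseteq N_\kappa[h][k].\]
By \ref{facts}(3) and \ref{levy}(4), the middle model is a small extension of the first. Now apply \ref{levy}(3).

Since $F\in N$, there are $r\in\HH$ and a formula $\psi$, with ordinals and $J_\kappa$ as further parameters, such that $F=\{x\in\HH:N_\kappa[G]\vDash\psi(x,r)\}$. By homogeneity, $x\in F$ iff there is a factor $h$ with $x,r\in N_\kappa[h]$ such that $\Levy(\mu,{<}\kappa)$ forces $\psi(x,r)$ over $N_\kappa[h]$. So let $B$ code $H(\kappa)^{N_\kappa}$ together with the set of $(\beta,p,\tau,\rho)\in H(\kappa)^{N_\kappa}$ for which $p$ forces in $\Levy(\mu,{<}\beta)$, over $N_\kappa$, that $\Levy(\mu,{<}\kappa)$ forces $\psi(\tau,\rho)$.
\end{proof}

\begin{Lem}\label{lem:circ}
In each small extension $V'$ of $V[K]$ there is an extension map $F\mapsto F^\circ$ from $(\HH,\pow(\HH)\cap N)$ to $H(\delta)^{V'}$, uniformly definable from parameters in $V[K]$. The statement $x\in F^\circ$ is absolute between $V'$ and its small extensions.
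\end{Lem}

\begin{proof}
In $V[K]$, $\pow(L_\kappa)^L$ is the union of countably many constructible families $\{A^n_\nu:\nu<\kappa\}$, each with a constructible enumeration. Let I play the sets $\{(\nu,x):x\in A^n_\nu\}$ against the constructible winning strategy of II. The sections of the answers give an extension map $A\mapsto A'$ from $(L_\kappa,\pow(L_\kappa)^L)$ to $L_\delta$ with values in $L$.

For $B\subseteq H(\kappa)^{N_\kappa}$ in $N_\kappa$, fix a $P_\kappa$-name $\dot B\subseteq L_\kappa$, and let $\hat B\in N_\delta$ be the interpretation of $(\dot B)'$ by $J_\delta$. By the $\lambda$-cc, every element of $H(\lambda)^{N_\lambda}$ has a name in $L_\lambda$. The forcing relation for a formula about $H(\lambda)$ with finitely many named predicates is definable over $L_\lambda$ from these names, uniformly in $\lambda\in\{\kappa,\delta\}$. Since $J_\kappa\subseteq J_\delta$, it follows that
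\begin{equation}\label{eq:first}
(H(\kappa)^{N_\kappa},\in,B)_B\prec(H(\delta)^{N_\delta},\in,\hat B)_B.
\end{equation}

Say that $V'$ is \emph{Levy over} an inner model $M\supseteq N_\delta$ if $H(\delta)^{V'}$ is the $H(\delta)$ of some $\Levy(\mu,{<}\delta)$-extension of $M$. By homogeneity, $M$ then determines which formulas with parameters from $M$ hold in $(H(\delta)^{V'},\in,\hat B)_B$. We claim:
\begin{itemize}
\item[(a)] $V'$ is Levy over $N_\delta[G\res\beta]$ for every $\beta<\kappa$.
\item[(b)] If $V''$ is a small extension of $V'$ and $x\in H(\delta)^{V'}$, then $V'$ and $V''$ are Levy over a common model containing $x$.
\end{itemize}

For $\mu=\omega_1$, repeated use of \ref{levy}(3) shows that $V'$ is itself a $\Levy(\omega_1,{<}\delta)$-extension of $N_\delta[G\res\beta]$. This gives (a). For (b), take a bounded part of this collapse that captures $x$, and use \ref{levy}(3) again.

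For $\mu=\omega$, a real of $V'$ or $V''$ has a name in $H(\delta)^V$ for some $\Levy(\omega,{<}\gamma)$, $\gamma<\delta$, followed by a countable poset. By the $\delta$-cc the name and the forcing lie in some $\bar V[C\res\gamma']$ with $\gamma'<\delta$. So the real lies in an extension of $L$ by a poset of size less than $\delta$. Thus \ref{levy}(2) applies to $V'$ and $V''$ over every such extension $L[h]\subseteq V'$. This gives (a) and (b).

Now we show that
\begin{equation}\label{eq:second}
(\HH,\in,B)_B\prec(H(\delta)^{V'},\in,\hat B)_B.
\end{equation}
Suppose that $\varphi(x)$ holds on the left. For some $\beta<\kappa$, $x$ has a $\Levy(\mu,{<}\beta)$-name $\tau\in H(\kappa)^{N_\kappa}$, and some $p\in G\res\beta$ forces in $\Levy(\mu,{<}\kappa)$ that $\varphi(\tau)$ holds in this structure. This forcing statement is first order over $H(\lambda)^{N_\lambda}$ with the relevant predicates, uniformly in $\lambda$. By \eqref{eq:first}, $p$ forces the corresponding statement in $\Levy(\mu,{<}\delta)$ over $N_\delta$. By (a), $\varphi(x)$ holds on the right.

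For each $F$, fix in $V[K]$ a definition as in Lemma~\ref{lem:def}. Let $F^\circ$ be the set with the same definition over $(H(\delta)^{V'},\in,\hat B)$. This is an extension map by \eqref{eq:second}, and (b) gives the absoluteness.
\end{proof}

\subsection{Good promises}

\begin{proof}[Proof of Theorem~\ref{thm:prep}]
Every $A\subseteq\HH$ in $V$ belongs to $N[g]$. Fix a $T$-name $\dot A\in N$ for it, using the canonical name for $A=g$. The set
\[F_A=\{(t,x)\in T\times\HH:t\Vdash\check x\in\dot A\}\]
is in $N$, and $(t,x)\in F_g$ iff $x\in t$.

Work in a small extension $V'$ of $V[K]$. $T^\circ$ consists of all functions in $H(\delta)$ whose domain is an ordinal. For a promise $\Gamma$ put $t_\Gamma=\{x:(g,x)\in\Gamma\}$. Call $\Gamma$ \emph{good} if
\[g\subseteq t_\Gamma\in T^\circ\quad\text{and}\quad(t_\Gamma,x)\in F_A^\circ\ \text{ for all }(A,x)\in\Gamma.\]
The promise $\{g\}\times g$ is good. By elementarity, $(t,x)\in F_A^\circ$ persists when $t$ is extended, and this gives (B1). (B2) follows from Lemma~\ref{lem:circ}.

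For (B3), let $\Gamma$ be good. $T^\circ$ is ${<}\delta$-closed, and only $\delta$ of its dense subsets are definable with parameters in $(H(\delta),\in,F^\circ)_F$. So in $V'$ there is a function $g':\delta\to H(\delta)$ that extends $t_\Gamma$ and has an initial segment in each of them. Put
\[A^*=\{x:(g'\res\varepsilon,x)\in F_A^\circ\text{ for some }\varepsilon<\delta\}.\]

We check that this is an extension map. For a formula $\varphi$ in the language of $(\HH,\in,A)_A$, let $F_\varphi\in N$ be the set of $(t,\vec x)$ such that $t$ forces $\varphi(\vec x)$ to hold in $(\HH,\in,\dot A)_A$. The recursive clauses of the forcing relation for $\wedge$, $\neg$ and $\exists$ are first order statements about these sets, so they also hold for the $F_\varphi^\circ$. By the choice of $g'$, the usual induction on formulas gives
\[(H(\delta),\in,A^*)_A\vDash\varphi(\vec x)\quad\text{iff}\quad(g'\res\varepsilon,\vec x)\in F_\varphi^\circ\text{ for some }\varepsilon<\delta.\]
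If $\varphi(\vec x)$ holds in $(\HH,\in,A)_A$, then $(g\res\varepsilon,\vec x)\in F_\varphi\subseteq F_\varphi^\circ$ for some $\varepsilon<\kappa$. Since $g\subseteq g'$, $\varphi(\vec x)$ also holds in $(H(\delta),\in,A^*)_A$.

Clearly $*$ keeps $\Gamma$. If $*$ keeps a promise $\Gamma'$, then a single $\varepsilon$ with $\kappa\leq\varepsilon<\delta$ witnesses $x\in A^*$ for all $(A,x)\in\Gamma'$. The promise $\Gamma'\cup(\{g\}\times(g'\res\varepsilon))$ is good and is kept by $*$. This proves (B3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Each of (2) and (3) implies (1). By Theorem~\ref{thm:lower}, each of (1) and (4) implies (4) in $L$. Starting from (4) in $L$, apply Theorem~\ref{thm:prep} and then Theorem~\ref{thm:force}. The second forcing preserves cofinalities and adds no reals. For $\mu=\omega$ we obtain (2), and for $\mu=\omega_1$ we obtain (3).
\end{proof}

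\end{document}
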